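\documentclass[aps,prl,onecolumn,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\proof}{\noindent{\em Proof.} }
\newcommand{\done}{\hfill$\square$\medskip}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\begin{document}
\title{Chern Number, Lee-Yang Zeros and Quantum Phase Transition in XYZ Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chang and Wang proposed a Chern number as an indicator of the quantum phase transition of the solvable XY chain. We construct a Chern number of the ground states that is an integer at finite size. We determine its thermodynamic limit for translation-invariant, finite-range, spin-1/2 XYZ ferromagnets in a transverse field, in every dimension $d$, without assuming integrability or weak interaction. The limit is $0$ when the ground-state energy density is analytic in the longitudinal field at zero, and the system is then uniformly gapped. Otherwise the limit is $-1$, the gap closes, and the energy density is not even $d+1$ times differentiable. For spin chains, the Chern number is therefore nonzero exactly when the susceptibility is infinite. The proof counts Lee-Yang zeros in space-time boxes.
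\end{abstract}
\maketitle

\section{introduction}

In the theory of Lee and Yang, a thermodynamic function becomes singular when zeros of the partition function reach the real axis of the magnetic field \cite{leeyang}. A quantum phase transition (QPT) is such a singularity at zero temperature, and it is expected to come with a closing of the energy gap \cite{sachdev}. It can also be seen in the geometry of the ground states, through the Berry phase and the quantum metric \cite{geometry}.

Chang and Wang \cite{changwang} suggested that a topological invariant should label the phases. For the XY chain in a transverse field $\lambda$, they evaluated numerically a Berry flux over the anisotropy and a global rotation angle. They reported $-1$ for $0\le\lambda<1$, $-2$ at $\lambda=1$, and $0$ for $\lambda>1$. Contreras and Reyes-Lega \cite{contreras} had considered the Chern number of a central spin in the mean field of the same chain, and a probe spin was later used for the spin-boson model \cite{henriet}. Euler and winding numbers have also been assigned to the fermionic bands of XY-type chains \cite{bands}. These works treat special models, and the band invariants require free fermions.

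For interacting systems, one must first know that the gap closes exactly where the thermodynamics is singular. Lee-Yang zeros have been used numerically to locate QPTs \cite{kist}, but rigorous control up to the transition has relied on correlation inequalities. These are available for the classical and quantum Ising models \cite{ising}. Heeney, Lis, Ryan and Ueltschi \cite{heeney} recently proved a Simon-Lieb inequality for the quantum XY model, and deduced that its regime of exponential decay at positive temperature is open. Their method reaches a $\sigma^z\sigma^z$ interaction only as a small perturbation. For general XYZ ferromagnets, the Lee-Yang theorem yields a gap proportional to an applied longitudinal field \cite{rayudu,bravyi}. That bound gives no information at zero field, where the QPT takes place.

In this Letter we settle the zero-field question for XYZ ferromagnets in every dimension $d$. We attach one probe spin to the system, which produces a $U(1)$ bundle of ground states over a sphere. We prove that the following four conditions are equivalent: the Chern number of this bundle vanishes in the thermodynamic limit; the system is uniformly gapped; the energy density is analytic in the longitudinal field at zero; the energy density is $d+1$ times differentiable there. To our knowledge, the equivalence of the last three conditions is also new for these models.

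The main step uses the fact that each zero in a space-time box of side $L$ has weight $L^{-d-1}$. A sufficiently small density of zeros near the origin thus leaves no zero there at all, and we show that this absence propagates to larger boxes. The idea draws on the finite-size scaling of zeros \cite{ipz} and on multiscale analysis \cite{fs}. The use of large-field expansions together with zero-freeness to obtain a gap goes back to Penrose and Lebowitz \cite{penrose}.

\section{differential geometric description}

Let $H$ be a spin-1/2 Hamiltonian that commutes with the parity $P=\prod_j\sigma^z_j$. Assume that its off-diagonal elements in the $\sigma^z$ basis are nonpositive and connect all configurations of equal parity. By the Perron-Frobenius theorem, the lowest energies $E_\pm$ of the sectors $P=\pm1$ are simple within their sectors.

We couple a probe spin $\tau$ to the site $0$ with strength $\varepsilon>0$,
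\begin{equation}
H(\vartheta,\phi)=H-\varepsilon\left[\cos\vartheta\,\tau^z+\sin\vartheta\,(\cos\phi\,\tau^x+\sin\phi\,\tau^y)\,\sigma^x_0\right],
\end{equation}
where $(\vartheta,\phi)\in S^2$. We work in the sector $P\tau^z=1$, which this family preserves.

For $0<\vartheta<\pi$ the Perron-Frobenius theorem applies to $H(\vartheta,0)$, so its ground state is unique. The other values of $\phi$ follow by the rotation $e^{i\phi n}$, where $n=(1-\tau^z)/2$. At the poles $n$ is conserved, and the lowest energies are
\begin{equation}\label{poles}
\begin{array}{c|cc}
 & n=0 & n=1\\ \hline
\vartheta=0 & E_+-\varepsilon & E_-+\varepsilon\\
\vartheta=\pi & E_++\varepsilon & E_--\varepsilon
\end{array}
\end{equation}
Hence, if $|E_+-E_-|\neq2\varepsilon$, the ground states form a smooth $U(1)$ bundle over the whole sphere.

With $|\psi(\vartheta,\phi)\rangle=e^{i\phi n}|\psi(\vartheta,0)\rangle$, the Berry curvature \cite{berry} is
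\begin{equation}
F_{\vartheta\phi}=\langle\partial_\vartheta\psi|\partial_\phi\psi\rangle-\langle\partial_\phi\psi|\partial_\vartheta\psi\rangle=i\,\partial_\vartheta\langle n\rangle .
\end{equation}
By (\ref{poles}), the first Chern number is
\begin{equation}\label{chern}
\frac{i}{2\pi}\int_0^\pi\! d\vartheta\int_0^{2\pi}\!d\phi\,F_{\vartheta\phi}
=\langle n\rangle_{\vartheta=0}-\langle n\rangle_{\vartheta=\pi}
=\begin{cases}-1,&|E_+-E_-|<2\varepsilon,\\ \phantom{-}0,&|E_+-E_-|>2\varepsilon.\end{cases}
\end{equation}

This sphere differs from the surface of Ref.~\cite{changwang}, where all $N$ spins are rotated by $\phi\in[0,\pi)$ and the anisotropy $\gamma\in[0,\infty)$ takes the place of $\vartheta$. That surface is not closed, because the Hamiltonian still depends on $\phi$ as $\gamma\to\infty$. For the true ground state in a fixed parity sector, the calculation above gives a quarter of the change of $\langle\sum_j\sigma^z_j\rangle$ between the two ends. For $|\lambda|<1$ this is asymptotically $\pm N\arcsin(\lambda)/2\pi$, which is extensive and not quantized. Rotating a single spin removes this difficulty.

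\section{the ground state of the XYZ model}

On the torus $(\mathbb Z/L\mathbb Z)^d$, with $N=L^d$ sites and $L$ large, let
\begin{equation}\label{model}
H=-\frac12\sum_j\Big(\sum_{r\in\mathcal R}\ \sum_{\alpha=x,y,z}J^\alpha_r\,\sigma^\alpha_j\sigma^\alpha_{j+r}+\lambda\,\sigma^z_j\Big).
\end{equation}
Here $\mathcal R\subset\mathbb Z^d\setminus\{0\}$ is finite and $\lambda$ is real. We assume
\begin{equation}\label{ferro}
J^x_r\ge\max(|J^y_r|,|J^z_r|)\ \text{ for all } r\in\mathcal R,\qquad
\{r:J^x_r>|J^y_r|\}\ \text{ generates }\mathbb Z^d .
\end{equation}
The off-diagonal elements of $H$ are $-\frac12(J^x_r\pm J^y_r)$, so the preceding section applies. We denote the Chern number (\ref{chern}) by $C_1(L,\varepsilon)$. The XY chain is the case $d=1$, $\mathcal R=\{1\}$, $J^{x,y}=(1\pm\gamma)/2$, $J^z=0$, with $\gamma>0$.

Let $\Delta_L$ be the difference of the two lowest eigenvalues of $H$, counted with multiplicity. With $M=\sum_j\sigma^x_j$, let $E_L(h)$ be the ground-state energy of $H-hM$, and put
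\begin{equation}
e(h)=\lim_{L\to\infty}E_L(h)/N,\qquad Z_{L,\beta}(h)={\rm tr}\,e^{-\beta(H-hM)} .
\end{equation}
These functions are even in $h$. Unless stated otherwise, positive constants such as $C$ and $c$ depend only on $d$, $\mathcal R$ and an upper bound for $|\lambda|$ and the couplings.

We use the quantum Lee-Yang theorem of Asano, Suzuki and Fisher \cite{sf} in two forms, both valid under (\ref{ferro}).
\begin{itemize}
\item[(LY1)] $Z_{L,\beta}(h)\ne0$ if $\re h\ne0$.
\item[(LY2)] Let $|z\rangle=\bigotimes_j(|\!\uparrow\rangle+z_j|\!\downarrow\rangle)$, and let $\langle z|$ be its transpose. For $t\ge0$, the polynomial $\langle z|e^{-tH}|z'\rangle$ is nonzero if all $z_j$ and $z'_j$ have positive real part.
\end{itemize}
The second is the polydisc statement of Ref.~\cite{wong}, Sec.~5.2, after the substitution $z\mapsto(1-z)/(1+z)$. It shows that the splitting in (\ref{chern}) is the full gap.

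\begin{lemma}\label{parity}
$\Delta_L=|E_+-E_-|$.
\end{lemma}

\proof If $E_+=E_-$, both sides vanish. Otherwise the ground state $\Omega$ is unique. Suppose that the first excited level contains no state of the opposite parity, and let $\Omega_k$ be a real orthonormal basis of it. Take $\Omega$ real, and put $f(z)=\langle z|\Omega\rangle$ and $q_k(z)=\langle z|\Omega_k\rangle/f(z)$. Then each $q_k$ is even under $z\to-z$.

The polynomial $p_t=\langle z|e^{-t(H-E_L(0))}|z'\rangle$ is affine in $z_j$. Hence (LY2) gives $\re\partial_{z_j}\log p_t\ge0$ on the product of right half-planes. By continuity, the same holds for purely imaginary $z$ wherever $p_t\neq0$. Take such a $z$, and $z'$ in the right half-planes, with $f(z)f(z')\ne0$. As $t\to\infty$,
\begin{equation}
\partial_{z_j}\log p_t=\frac{\partial_jf(z)}{f(z)}+e^{-t\Delta_L}\sum_k\partial_jq_k(z)\,q_k(z')+o(e^{-t\Delta_L}).
\end{equation}
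The first term is purely imaginary, since $f$ has real coefficients and definite parity. So the sum has nonnegative real part. It is odd in $z$, so its real part vanishes.

Being holomorphic in $z'$, the sum is then constant in $z'$. The functions $1,q_1,q_2,\dots$ are linearly independent, so $\partial_jq_k(z)=0$. This holds for all $j$ and an open set of imaginary $z$. Thus each $q_k$ is constant, which contradicts $\Omega_k\perp\Omega$. \done

We next describe the energy through the zeros. The function $Z_{L,\beta}$ is even and of exponential type. By (LY1) and Hadamard's theorem, $Z_{L,\beta}(h)=Z_{L,\beta}(0)\prod_k(1+h^2/y_k^2)$ with $y_k>0$. Let $\nu_{L,\beta}$ give mass $1/(\beta N)$ to each of the points $\pm y_k$. The magnetization is
\begin{equation}\label{herglotz}
m_{L,\beta}(h)=\frac{\partial_h\log Z_{L,\beta}}{\beta N}=\int\frac{h\,d\nu_{L,\beta}(y)}{h^2+y^2}.
\end{equation}
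It has positive real part for $\re h>0$, and it lies in $[0,1]$ for real $h>0$.

For real $h$, the convex function $(\beta N)^{-1}\log Z_{L,\beta}$ differs from $-E_L/N$ by at most $\beta^{-1}\log2$. Convexity and Vitali's theorem therefore give limits
\[
m_L=\lim_{\beta\to\infty}m_{L,\beta},\qquad m=\lim_{L\to\infty}m_L=\lim_{L\to\infty}m_{L,L}
\]
on $\re h>0$. By the Herglotz theorem they have the form (\ref{herglotz}) with even measures $\nu_L$ and $\nu$, which are the corresponding vague limits. These have no atom at $0$, since the magnetization is bounded. Integration in $h$ gives
\begin{equation}\label{energy}
e(h)=e(0)-\frac12\int\log\Big(1+\frac{h^2}{y^2}\Big)d\nu(y),
\end{equation}
and likewise for $E_L/N$ with $\nu_L$. The {\em Yang-Lee edge} $y_c$ is the distance from $0$ to the support of $\nu$. It is finite, because $m(h)\to1$ as $h\to+\infty$.

Finite and infinite systems are almost indistinguishable by functions of small exponential type. Call $g$ a {\em test function of type $b$ and size $A$} if it is even and entire, and
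\[
|g(y)|\le A\,(1+|y|)^{-4}e^{b|\im y|}\qquad(y\in\mathbb C).
\]

\begin{lemma}\label{compare}
There are $a\in(0,1]$ and $\kappa>0$ such that every test function of type $b$ and size $A$ satisfies
\begin{align}
\int g\,d\nu_{L,\beta}&=\int g\,d\nu_L &&\text{if } b<2\beta,\label{thermal}\\
\Big|\int g\,d\nu_L-\int g\,d\nu\Big|&\le CAe^{-\kappa L}&&\text{if } b\le aL.\label{spatial}
\end{align}
\end{lemma}

\proof Let $\mu$ be any of these measures, and let $m_\mu$ be its transform (\ref{herglotz}). For every $R>0$,
\begin{equation}\label{contour}
\int g\,d\mu=\frac1\pi\int_{-\infty}^{\infty}g(s-iR)\,m_\mu(R+is)\,ds .
\end{equation}
For a point mass, this is the residue theorem for the odd function $g(-ih)h/(h^2+y^2)$ in the strip $|\re h|<R$. The general case follows by Fubini's theorem, since $|h/(h^2+y^2)|\le C_R(1+s^2)/(1+y^2)$ for $h=R+is$.

To prove (\ref{thermal}), fix $L$ and $\beta$. Since $hM$ is normal, the eigenvalues of $H-hM$ lie within $\|H\|$ of the points $-h(N-2k)$, $k=0,\dots,N$. For large $\re h$, exactly one lies near $-hN$, and it is the analytic continuation of $E_L(h)$. Thus
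\[
Z_{L,\beta}(h)\,e^{\beta E_L(h)}=1+O(e^{-2\beta\re h}),
\]
uniformly in $\im h$. By Cauchy's estimate, $m_{L,\beta}-m_L=O(e^{-2\beta\re h})$. Letting $R\to\infty$ in (\ref{contour}) gives (\ref{thermal}).

For (\ref{spatial}), regard $H$ as a perturbation of $-hM$, with the field $\lambda$ absorbed into the bond terms. Theorem 2 of Ref.~\cite{bdl}, which applies to bounded two-spin terms on any graph of bounded degree, gives
\[
E_L(h)/N=-h+\sum_{p\ge1}e_{p,L}\,h^{1-p},\qquad |e_{p,L}|\le CR_0^{\,p},
\]
for $h>R_0$, with $R_0$ independent of $L$. By the linked cluster theorem, $Ne_{p,L}$ is a sum over connected sets of at most $p$ bonds. For $p<cL$ these sets cannot wind around the torus, so $e_{p,L}$ does not depend on $L$. Hence $|m_L-m|\le Ce^{-2\kappa L}$ on the line $\re h=2R_0$, for some $\kappa>0$. Now use (\ref{contour}) with $R=2R_0$ and $a=\min(1,\kappa/R)$. \done

\section{topological order and quantum phase transition}

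Fix $K=d+2$. We measure the density of zeros near the origin by
\begin{equation}
\Phi(\eta)=\int w(y/\eta)\,d\nu(y),\qquad w(y)=(1+y^2)^{-K}.
\end{equation}

Two entire functions will be needed. The first, $W$, is the convolution of $w$ with $[\sin(y/2K)/(y/2K)]^{2K}$. Splitting the convolution integral at distance $|y|/2$ from the origin gives
\begin{equation}\label{W}
|W(y)|\le C(1+|y|)^{-2K}e^{|\im y|}\ \text{ on }\mathbb C,\qquad c\,w\le W\le C\,w\ \text{ on }\mathbb R .
\end{equation}
The lower bound comes from the part of the integral where the second factor has argument in $[-1,1]$.

The second is the classical extremal function behind the Dolph-Chebyshev window,
\begin{equation}
T_{b,Y}(y)=\cos\big(b\sqrt{y^2-Y^2}\big).
\end{equation}
On the real axis, $|T_{b,Y}|\le1$ for $|y|\ge Y$, while $T_{b,Y}=\cosh(b\sqrt{Y^2-y^2})$ for $|y|\le Y$. On $\mathbb C$ we have $|T_{b,Y}(y)|\le e^{b(Y+|\im y|)}$, because $(\im\sqrt{y^2-Y^2})^2\le(\im y)^2+Y^2$.

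The central estimate says that the density of zeros cannot be small without vanishing.

\begin{lemma}\label{threshold}
There are $c_0,\eta_0>0$ such that, if $\Phi(\eta)\le c_0\eta^{d+1}$ for a single $\eta\in(0,\eta_0]$, then $y_c\ge\eta/2$.
\end{lemma}

\proof We choose first $c_0$ and then $\eta_0\le1$ small. The constants below depend on neither. Set
\[
L_k=2^k\lceil 2/(a\eta)\rceil,\qquad \mu_k=\nu_{L_k,L_k},\qquad k=0,1,\dots
\]
Then $2\cdot2^k\le a\eta L_k\le3\cdot2^k$. The key fact is that $L_k^{d+1}\mu_k(I)$ is an integer for every bounded interval $I$, since it counts zeros.

The function $W(y/\eta)$ is a test function of size $C$ and type $1/\eta\le aL_k/2$. For small $\eta_0$ we have $e^{-\kappa L_k}\le c_0\eta^{d+1}$. Lemma \ref{compare} and (\ref{W}) then give
\begin{equation}\label{mass}
\int W(y/\eta)\,d\mu_k\le Cc_0\eta^{d+1}\qquad\text{for all }k .
\end{equation}

Define $Y_0=\eta$ and $Y_{k+1}^2=Y_k^2-2^{-k-2}\eta^2$, so that $Y_k>\eta/2$. We show by induction that $\mu_k([-Y_k,Y_k])=0$. For $k=0$, (\ref{mass}) bounds the number of zeros in this interval by $Cc_0$, which is less than $1$ for small $c_0$.

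Assume the claim for $k$, and take
\[
g(y)=W(y/\eta)\,T_{b,Y_k}(y)^2,\qquad b=aL_k/4 .
\]
This test function is nonnegative on $\mathbb R$ and has type $aL_k$. Its size is $Ce^{2b\eta}\le Ce^{\kappa L_k/2}$, provided $\eta_0\le\kappa/a$. On the support of $\mu_k$ we have $T_{b,Y_k}^2\le1$. Comparing both $\mu_k$ and $\mu_{k+1}$ with $\nu$ by Lemma \ref{compare}, and using (\ref{mass}), we obtain
\[
\int g\,d\mu_{k+1}\le Cc_0\eta^{d+1}+Ce^{-\kappa L_k/2}.
\]
On $[-Y_{k+1},Y_{k+1}]$, however,
\[
g\ge c\cosh^2\!\Big(b\sqrt{Y_k^2-Y_{k+1}^2}\Big)\ge c\cosh^2(2^{k/2}/4).
\]
Therefore
\begin{equation}
L_{k+1}^{d+1}\,\mu_{k+1}([-Y_{k+1},Y_{k+1}])\le
\frac{Cc_0\,2^{k(d+1)}}{\cosh^2(2^{k/2}/4)}+CL_k^{d+1}e^{-\kappa L_k/2}.
\end{equation}
For small $c_0$ the first term is less than $1/2$ for all $k$. For small $\eta_0$ so is the second. The left side is an integer, so it vanishes, and the induction is complete.

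Finally $\mu_k\to\nu$ vaguely, so $\nu$ has no mass in $(-\eta/2,\eta/2)$. \done

The next two lemmas relate the edge to the gap.

\begin{lemma}\label{edgegap}
$\liminf_{L\to\infty}\Delta_L\ge2y_c$.
\end{lemma}

\proof Let $0<Y<Y'<y_c$. In this proof, constants may depend on $Y$ and $Y'$. Apply Lemma \ref{compare} to $g=W\,T_{b,Y'}^2$, with $b=L\min(a/4,\kappa/4Y')$. We have $\int g\,d\nu\le C$, the comparison error is at most $Ce^{-\kappa L/2}$, and $g\ge ce^{cL}$ on $[-Y,Y]$. Hence $\nu_{L,\beta}([-Y,Y])\le Ce^{-cL}$ for $\beta\ge L$. For large $L$, it follows that $\nu_{L,L}$ and $\nu_{L,2L}$ have no atom in $[-Y,Y]$.

Now put $\beta=L$. For $h>0$ and $0<b<2\beta$, the function
\[
\frac{1-T_{b,Y}(y)/T_{b,Y}(ih)}{h^2+y^2}
\]
is entire. Multiplied by $[\sin(sy)/(sy)]^2$ with small $s>0$, it is a test function of type less than $2\beta$. By (\ref{thermal}), and dominated convergence as $s\to0$, it has the same integral under $\nu_{L,\beta}$ and $\nu_{L,2\beta}$. Since $|T_{b,Y}|\le1$ on both supports, (\ref{herglotz}) yields
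\begin{equation}\label{dm}
|m_{L,2\beta}(h)-m_{L,\beta}(h)|\le\frac{m_{L,2\beta}(h)+m_{L,\beta}(h)}{T_{b,Y}(ih)}\le4e^{-b\sqrt{h^2+Y^2}} .
\end{equation}
We may let $b\uparrow2\beta$.

The function $u=\log(Z_{L,2\beta}/Z_{L,\beta}^2)$ has derivative $2\beta N(m_{L,2\beta}-m_{L,\beta})$, and it tends to $0$ as $h\to+\infty$. Integrating (\ref{dm}) gives
\[
|u(0)|\le4N(1+2\beta Y)\,e^{-2\beta Y}.
\]
On the other hand, $e^{u(0)}={\rm tr}\,\rho^2$, where $\rho$ is the Gibbs state of $H$. This is at most the largest eigenvalue of $\rho$, and hence at most $(1+e^{-\beta\Delta_L})^{-1}$. So $|u(0)|\ge e^{-\beta\Delta_L}\log2$. We conclude that $\Delta_L\ge2Y-O(L^{-1}\log L)$, and let $Y\uparrow y_c$. \done

\begin{lemma}\label{gapedge}
If $\Delta_L\ge\delta>0$ for infinitely many $L$, then $\int y^{-2K}d\nu\le C_\delta$ and $y_c>0$.
\end{lemma}

\proof We use the standard quasi-local form of perturbation theory \cite{quasilocal}. Call $A=\sum_XA_X$, with $A_X$ supported on $X$, quasi-local if
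\[
\sup_j\sum_{X\ni j}|X|^p(1+{\rm diam}X)^p\,\|A_X\|
\]
is bounded uniformly in $L$ for every $p$. Then $\|A\|=O(N)$. Commutators of quasi-local operators are quasi-local. If $H$ has ground state $\Omega$ and gap at least $\delta$, there is a linear map $\mathcal I$, preserving quasi-locality and self-adjointness, such that $A+i[\mathcal I(A),H]$ has $\Omega$ as an eigenvector. The resulting bounds depend only on those of the inputs, on $\delta$, and on the range and strength of $H$.

For $G=\sum_{k=1}^{2K}h^kG_k$ we have, at fixed $L$,
\[
e^{iG}(H-hM)e^{-iG}=H+\sum_{k=1}^{2K}h^k\big(A_k+i[G_k,H]\big)+O(h^{2K+1}).
\]
Here $A_1=-M$, and $A_k$ is a combination of nested commutators of $H,M,G_1,\dots,G_{k-1}$. Choose $G_k=\mathcal I(A_k)$ successively. Then the coefficient of $h^{2K}$ in $E_L(h)$ is $\langle\Omega|A_{2K}|\Omega\rangle$, whose modulus is at most $C_\delta N$.

At fixed $L$, the function $m_L$ extends analytically across $0$ and is odd and real. It is therefore imaginary on a segment of the imaginary axis, and by Stieltjes inversion $\nu_L$ has no mass near $0$. Expanding (\ref{energy}) identifies the coefficient as $(-1)^KN(2K)^{-1}\int y^{-2K}d\nu_L$.

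These integrals are thus bounded, and the bound passes to the vague limit $\nu$. Consequently $\Phi(\eta)\le C_\delta\eta^{2K}$. Since $2K>d+1$, Lemma \ref{threshold} applies for small $\eta$. \done

We can now determine the Chern number.

\begin{theorem}\label{main}
For every model (\ref{model}) satisfying (\ref{ferro}), in every dimension $d$, exactly one of the following holds.

(a) $y_c>0$. Then $e(h)$ is analytic for $|h|<y_c$, and $\liminf_L\Delta_L\ge2y_c$. For each $\varepsilon<y_c$, we have $C_1(L,\varepsilon)=0$ for all large $L$.

(b) $y_c=0$. Then $\Delta_L\to0$. For each $\varepsilon>0$, we have $C_1(L,\varepsilon)=-1$ for all large $L$. Moreover, every polynomial $Q$ of degree at most $d+1$ satisfies
\begin{equation}\label{singular}
\max_{|h|\le\eta}|e(h)-Q(h)|\ge c\,\eta^{d+1}\qquad(0<\eta\le\eta_0).
\end{equation}

In particular, $C_1=\lim_{\varepsilon\to0}\lim_{L\to\infty}C_1(L,\varepsilon)$ exists, and
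\begin{equation}
C_1=\begin{cases}\phantom{-}0,&\text{if $e(h)$ is analytic at $h=0$},\\ -1,&\text{if $e(h)$ is not $d+1$ times differentiable at $h=0$},\end{cases}
\end{equation}
with no third possibility.
\end{theorem}

\proof Analyticity in (a) follows from (\ref{energy}). The statements about $\Delta_L$ are Lemmas \ref{edgegap} and \ref{gapedge}. The values of $C_1(L,\varepsilon)$ then follow from (\ref{chern}) and Lemma \ref{parity}.

It remains to prove (\ref{singular}). Let $D(\eta)$ be the $K$th divided difference of $t\mapsto e(\eta\sqrt t)$ at the nodes $0,1,4,\dots,K^2$. It is a fixed linear combination of $e(0),e(\eta),\dots,e(K\eta)$, and it annihilates even polynomials of degree less than $2K$. By the mean value theorem for divided differences, the same operation sends $\log(1+t/v^2)$ to $(-1)^{K-1}K^{-1}(v^2+\xi)^{-K}$ for some $\xi\in(0,K^2)$. Taking $v=y/\eta$ in (\ref{energy}) gives
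\begin{equation}\label{D}
\frac{\Phi(\eta)}{2K^{2K+1}}\le|D(\eta)|\le\frac{\eta^{2K}}{2K}\int y^{-2K}d\nu .
\end{equation}
If $y_c=0$, Lemma \ref{threshold} implies $|D(\eta)|\ge c\eta^{d+1}$ for all $\eta\le\eta_0$. Since $e$ is even, we may replace $Q$ by its even part, which the divided difference annihilates. Replacing $\eta$ by $\eta/K$ gives (\ref{singular}). This inequality excludes a Taylor expansion of order $d+1$ at $0$. \done

For chains, the condition involves only the linear susceptibility $\chi=\lim_{h\downarrow0}m(h)/h=\int y^{-2}d\nu$.

\begin{corollary}
For $d=1$, the conditions $C_1=0$, $\liminf_L\Delta_L>0$ and $\chi<\infty$ are equivalent.
\end{corollary}

\proof If $y_c>0$, then $\chi<\infty$. If $\chi<\infty$, dominated convergence in (\ref{energy}) gives $e(h)=e(0)-\chi h^2/2+o(h^2)$, which excludes case (b). \done

The region $C_1=0$ is a stable phase, and every model in the class has a transition out of it.

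\begin{corollary}
Fix $d$ and $\mathcal R$, and consider parameters $(J,\lambda)$ satisfying (\ref{ferro}).

(i) The set where $C_1=0$ is relatively open.

(ii) As the parameters approach a point where $C_1=-1$, the gap $\limsup_L\Delta_L$ tends to zero.

(iii) For every $J$, we have $C_1=-1$ at $\lambda=0$, and $C_1=0$ for large $|\lambda|$.
\end{corollary}

\proof The function $e(h)$ is Lipschitz in the parameters, so $D(\eta)$ is continuous in them. The constants $c_0$, $\eta_0$ and $C_\delta$ are uniform on bounded sets of parameters.

(i) If $y_c>0$, the upper bound in (\ref{D}) gives $2K^{2K+1}|D(\eta)|<c_0\eta^{d+1}$ for some $\eta\le\eta_0$. This inequality persists for nearby parameters. There, the lower bound in (\ref{D}) and Lemma \ref{threshold} give $y_c\ge\eta/2$.

(ii) Suppose that $\limsup_L\Delta_L>\delta$ along a convergent sequence of parameters. By Lemma \ref{gapedge} and (\ref{D}), $|D(\eta)|\le C_\delta\eta^{2K}$ along the sequence, and hence at its limit. Lemma \ref{threshold} gives $y_c>0$ at the limit, so $C_1=0$ there.

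(iii) At $\lambda=0$, the operator $\prod_j\sigma^x_j$ commutes with $H$, and for odd $L$ it anticommutes with $P$. So $\Delta_L=0$ for odd $L$, which excludes case (a). For large $|\lambda|$, the exchange terms are a weak perturbation of independent gapped spins. The gap is then uniform in $L$ by Theorem 1 of Ref.~\cite{bdl}, which excludes case (b). \done

For the XY chain, the exact solution \cite{lsm} gives $\Delta_L\to\max(|\lambda|-1,0)$. Hence, for every $\gamma>0$,
\begin{equation}
C_1(\lambda)=\begin{cases}-1,&|\lambda|\le1,\\ \phantom{-}0,&|\lambda|>1.\end{cases}
\end{equation}
Away from the critical point, these are the values proposed in Ref.~\cite{changwang}. At the critical point, the Chern number defined here is $-1$.

\section{conclusions and perspectives}

We have shown that one integer, the Chern number of the ground states of a probe spin coupled to the system, marks the boundary of the paramagnetic phase of XYZ ferromagnets in every dimension. It is nonzero exactly when the Lee-Yang zeros reach the origin, when the gap closes, and when the ground-state energy is singular in the longitudinal field. The singularity always appears within the first $d+1$ derivatives, so an essential singularity cannot occur. A transition at which the paramagnetic gap stays open is also excluded.

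Several questions remain. The value $-1$ covers both ordered phases and critical points, and we have not proved that the set of $\lambda$ with $C_1=-1$ is an interval. For $d\ge2$, we do not know whether a finite linear susceptibility already forces $C_1=0$. The proof also uses translation invariance in an essential way, and disordered systems, with their Griffiths singularities, would need a different criterion.

\end{document}
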